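\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{theo}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{ex}[dfn]{Example}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ten}{\mathbin{\otimes}}
\newcommand{\Ell}{\mathord{\mathrm{Ell}}}
\newcommand{\SL}{\mathord{\mathrm{SL}}}
\newcommand{\Pf}{\mathord{\mathrm{Pf}}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\Rem}{\noindent {\it Remark. }}

\title{On elementary equivalence of noncommutative tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two irrational rotation algebras have isomorphic ultrapowers only if
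they are isomorphic, so the first order theory of $A_{\theta}$ determines $\theta$ up to
sign and integer translation. In fact, $A_{\theta}$ is the only model of its theory
among separable simple nuclear $C^{*}$-algebras which satisfy the UCT.
The proof uses property (T) to describe finite sets of $K$-theory classes by a single
formula, and in this way interprets the ring of integers together with its action on
$K$-theory. We also determine when two simple noncommutative tori of dimension $d$ are
elementarily equivalent. Those with algebraic parameters are again determined by their
theory, while for $d\geq 3$ almost all of them have one and the same theory.
\end{abstract}

\maketitle

\section*{Introduction}

The irrational rotation algebra $A_{\theta}$ is generated by two unitaries which commute
up to the factor $e^{2\pi i\theta}$. These algebras, and the noncommutative tori of higher
dimension, are among the basic examples on which invariants of simple $C^{*}$-algebras are
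tested. By the work of Rieffel \cite{Rie81} and of Pimsner and Voiculescu \cite{PV},
the algebras $A_{\theta}$ and $A_{\theta'}$ are isomorphic exactly when
$\theta'\in\pm\theta+\ZZ$, because the trace maps $K_{0}(A_{\theta})$ onto $\ZZ+\theta\ZZ$.
A more recent invariant of a $C^{*}$-algebra is its theory in continuous first order logic
(see \cite{BBHU,FHL,FHS}). Two algebras with the same theory are called elementarily
equivalent, and this happens precisely when they have isomorphic ultrapowers.

Our purpose is to decide which irrational rotation algebras, and more generally which
simple noncommutative tori, are elementarily equivalent.
Separable UHF algebras are distinguished from each other by their theories, while
separable AF algebras are not \cite{Car}. The closest earlier work is the study of
$K$-theory in the memoir of Farah, Hart, Lupini, Robert, Tikuisis, Vignati and Winter
\cite[Sections 3.11 and 3.12]{FHL}, and the comparison of the infinitary theories of
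an AF algebra and of its dimension group in \cite{DVVV}.
We know of no earlier result which shows that the theory of $A_{\theta}$ depends on the
irrational number $\theta$ at all. The classical invariants are of no immediate use here.
The ordered groups $\ZZ+\theta\ZZ$ are all elementarily equivalent by a theorem of
Robinson and Zakon \cite{RZ}, and the trace takes every value in $[0,1]$ on
the projections of a non-trivial ultrapower of $A_{\theta}$.
We shall see that the theory of the algebra contains much more than the theory of its
$K$-groups. In particular, it can say that given classes generate $K_{0}$.

In Section \ref{section:dr} we fix a class of simple $C^{*}$-algebras of real rank zero,
which we call admissible, and we express linear equations and inequalities in the group
$$ K(A)=K_{0}(A)\oplus K_{1}(A) $$
by formulas. Section \ref{section:bd} contains the main construction. Given a sequence
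$x_{0},\ldots,x_{N}$ in $K(A)^{m}$ whose traces decrease fast enough,
we find elements of $A$, as many as a bound independent of $N$ allows, from which a fixed
formula recovers the set of all the sums
$$ \sum_{k\in I}x_{k}\;,\qquad I\subset\{0,\ldots,N\}\;. $$
For this we cut $A$ into blocks which carry inequivalent irreducible representations of
$\SL_{3}(\ZZ)$. That property (T) separates such representations uniformly is
a familiar tool, used by Wassermann \cite{Was} and, in the language of quantum expanders,
by Pisier \cite{Pis}. The use of a spectral gap to define commutants is also known,
in the tracial setting \cite{Gol}. A spectral gap controls only an averaged
norm, which does not see $K$-theory. We therefore link the blocks into a chain which starts
at the trivial representation, where the averaged norm is the operator norm,
and we carry the exact $K$-theory classes along this chain.

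In Section \ref{section:mk} we deduce that membership in the subgroup
generated by given elements of $K(A)^{m}$ is expressed by a formula. This
interprets the ring $\ZZ$ and its action on $K(A)$. It follows that elementarily
equivalent admissible algebras with finitely generated $K$-theory have
systems of generators with the same arithmetical properties. If the trace is unique and
maps $K_{0}$ onto a group of rank two, then their ordered $K$-theories are isomorphic.

Section \ref{section:nt} applies this to noncommutative tori. We prove that
$A_{\theta}$ and $A_{\theta'}$ are elementarily equivalent if and only if
$$ \theta'\in\pm\theta+\ZZ\;, $$
and that the same condition characterizes isomorphism of their sequence algebras.
Moreover, any separable simple nuclear $C^{*}$-algebra which satisfies the universal
coefficient theorem (UCT) and is elementarily equivalent to $A_{\theta}$ is isomorphic
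to it (Theorem \ref{theo:rot}). Two simple tori of dimension $d$ are
elementarily equivalent if and only if their parameters lie in the same
isomorphism invariant arithmetical sets (Theorem \ref{theo:tori}).
For $d\geq 3$ this is strictly weaker than isomorphism, although the two notions
agree if one of the tori has algebraic parameters.

All $C^{*}$-algebras in this paper are unital, and no set theoretic hypothesis
beyond ZFC is used. We do not treat the tori which are not simple, in particular
the rational rotation algebras.

\section{Definable relations}  \label{section:dr}

Here we introduce the algebras we work with, and explain how statements
about their $K$-theory are turned into formulas. We start with
the necessary model theory (see \cite{BBHU,FHL}).

A {\em formula} is an expression obtained from norms of $*$-polynomials
by applying continuous real functions and by taking suprema and infima over the
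unit ball. A {\em sentence} is a formula without free variables.
Two $C^{*}$-algebras are {\em elementarily equivalent}, written $A\equiv B$,
if every sentence takes the same value in both. By the theorems of \L o\'{s} and
Keisler--Shelah, this is the case if and only if some ultrapower of $A$ is isomorphic to some
ultrapower of $B$.

We shall use the word formula in a slightly wider sense. We allow
norms of matrices of $*$-polynomials, and we allow suprema and infima over balls in
$M_{n}(A)$, over projections, over unitaries and over partial isometries.
An element of any of these kinds in an ultrapower is represented by a
family of elements of the same kind, so the theorem of \L o\'{s} remains true.
Hence sentences in the wider sense also take the same values in elementarily
equivalent algebras.

Denote by $T(A)$ the compact convex set of tracial states of $A$.

\begin{dfn} \rm \label{dfn:adm}
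A simple $C^{*}$-algebra $A$ with $T(A)\neq\emptyset$ is {\em admissible} if
\begin{enumerate}
\item [(i)]   $A$ has real rank zero and stable rank one,
\item [(ii)]  any $g\in K_{0}(A)$ with $\tau(g)>0$ for all $\tau\in T(A)$ is positive, and
\item [(iii)] the functions $\tau\mapsto\tau(g)$, $g\in K_{0}(A)$, are uniformly dense in
              the space of continuous affine real functions on $T(A)$.
\end{enumerate}
\end{dfn}

\Rem
R{\o}rdam \cite{Ror} proved that a simple exact finite $C^{*}$-algebra of real rank zero
has all these properties if it is $\JS$-stable, where $\JS$ is the Jiang--Su algebra.
\vspace{2mm}

Let $A$ be admissible. An inequality involving an unspecified $\tau$ is always meant for all
$\tau\in T(A)$. All traces are faithful, so the traces of a non-zero positive class are
bounded away from zero. Stable rank one implies cancellation of projections. Thus
$p$ is equivalent to a subprojection of $q$ if and only if $[p]\leq [q]$, and any
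class between $0$ and $[q]$ is the class of a subprojection of $q$. For
a non-zero projection $r\in A$, the corner $rAr$ again has real rank zero and stable rank
one, and the group of components of its unitary group is mapped isomorphically onto
$K_{1}(A)$ (see \cite{BP,Rie83,Rie87}).

We write the elements of $K(A)=K_{0}(A)\oplus K_{1}(A)$ as $x=(x^{0},x^{1})$, and put
$$ |x|=\sup_{\tau\in T(A)}|\tau(x^{0})|\;. $$
The notation $x\geq 0$ means that $x^{0}$ is positive and $x^{1}=0$, and $x>0$ means that
in addition $x\neq 0$. Operations on tuples are performed entrywise, and the norm or
seminorm of a tuple is the maximum over its entries.

A {\em cycle} is a triple $c=(p,p',y)$ of elements of $A$ such that $p$ and $p'$ are
projections and $1+y$ is unitary. Its class is
$$ [c]=([p]-[p'],[1+y])\in K(A)\;. $$
Two cycles at distance less than $1$ have the same class. The sum of two
cycles with entries in orthogonal corners is a cycle, and its class is the sum of the
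two classes. Denote by
$$ D(A)\subset K(A) $$
the set of classes of cycles. This set is closed under $x\mapsto -x$, it contains $K_{1}(A)$
and all classes between $0$ and $[1]$, and its elements satisfy $|x|\leq 1$.

\begin{prop} \label{prop:basic}
Let $A$ be admissible and let $x\in K(A)$.
\begin{enumerate}
\item [(i)]
      If $|x|<\eta$ and $r\in A$ is a projection with $\tau(r)>3\eta$, then $x$ is
      the class of a cycle with entries in $rAr$. In particular, $x\in D(A)$ if $|x|<1/3$.
\item [(ii)]
      For any $n\geq 1$ and $\eta>0$ there is $y\in K_{0}(A)$ with $|x-ny|<\eta$.
\item [(iii)]
      We have $x\geq 0$ if and only if $x=ky+y'$ for an integer $k\geq 0$ and
      some $y,y'\geq 0$ in $D(A)$. In particular, $D(A)$ generates $K(A)$.
\item [(iv)]
      For any non-zero projections $p,q\in A$ there is a non-zero partial isometry
      $v\in A$ with $v^{*}v\leq p$ and $vv^{*}\leq q$.
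\end{enumerate}
\end{prop}
\begin{proof}
All the classes below are provided by Definition \ref{dfn:adm} (iii),
which also gives part (ii) directly.

(i) Choose $h\in K_{0}(A)$ with $\eta<\tau(h)<2\eta$. Both $h+x^{0}$ and $h$ lie between $0$
and $[r]$, so they are the classes of projections $p,p'\leq r$. If $w$ is a unitary of
$rAr$ which represents $x^{1}$, then $(p,p',w-r)$ is a cycle of class $x$.

(iii) Suppose that $x>0$. Take $0<\eta<1$ with $\eta<\tau(x)$ and an integer $k>|x|$.
Choose $y\in K_{0}(A)$ with $\tau(x)-\eta<k\tau(y)<\tau(x)$. Then $y$ and $x-ky$ lie
between $0$ and $[1]$. The remaining assertions are clear.

(iv) Choose $h\in K_{0}(A)$ whose traces are positive and smaller than all the traces of $p$
and $q$. Both $p$ and $q$ have a subprojection of class $h$, and these are equivalent.
\end{proof}

Suppose that a subset $R(A)\subset D(A)^{n}$ is given for every admissible $A$.
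We say that the relation $R$ is {\em definable} if there is one formula $\varphi$ such that
$$ \varphi(c)=\left\{\begin{array}{ll} 1 & \textrm{if } [c]\in R(A)\;,\\
   0 & \textrm{if } [c]\notin R(A)\;,\end{array}\right. $$
for every admissible $A$ and every $n$-tuple $c$ of cycles in $A$.
For $n=0$ we speak of a definable statement. A definable statement has the same
truth value in any two elementarily equivalent admissible algebras.

\begin{prop} \label{prop:def}
Definable relations are closed under Boolean operations and under quantification over $D(A)$.
For any integers $a_{1},\ldots,a_{n}$, the relations
$$ \sum_{i}a_{i}x_{i}^{0}\geq 0\qquad\textrm{and}\qquad\sum_{i}a_{i}x_{i}^{1}=0 $$
are definable. Hence so are all linear equations and inequalities with integer
coefficients in $x_{1},\ldots,x_{n}$ and $[1]$.
\end{prop}
\begin{proof}
Conjunction, negation and the existential quantifier correspond to the minimum, to
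$\varphi\mapsto 1-\varphi$ and to the supremum over cycles.

We have $\sum_{i}a_{i}x_{i}^{0}=[P]-[P']$, where $P$ and $P'$ are diagonal matrices
formed from the projections in the given cycles. The infimum of $\|P'-X^{*}PX\|$ over
all contractive matrices $X$ is $0$ if $P'$ is equivalent to a subprojection of $P$,
and it is $1$ otherwise.

Similarly $\sum_{i}a_{i}x_{i}^{1}=[w]$, where $w$ is a word in the unitaries of the given
cycles. Put $w_{0}=1$ and $w_{4}=w$, and consider the infimum of $\max_{j}\|w_{j+1}-w_{j}\|$
over all unitaries $w_{1},w_{2},w_{3}$. If $[w]\neq 0$ it equals $2$, because unitaries at
distance less than $2$ are homotopic. If $[w]=0$, then $w$ is homotopic to $1$.
By a theorem of Lin \cite{Lin}, such a unitary in an algebra of real rank zero is a limit
of unitaries with finite spectrum. These have the form $e^{ih}$ with $h=h^{*}$ and
$\|h\|\leq\pi$, so the infimum is at most $|e^{i\pi/4}-1|<1$.

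In both cases it remains to compose with a suitable continuous function.
\end{proof}

\section{Block decompositions}  \label{section:bd}

In this section we show that finite subsets of $K(A)^{m}$ of arbitrary size can be
described by one formula with parameters.

The group $\Gamma=\SL_{3}(\ZZ)$ has property (T) (see \cite{BHV}). Thus there are
a finite set $F\subset\Gamma$ and a constant $\kappa\geq 1$ such that
\begin{equation} \label{eq:T}
1-\Pi\leq\frac{\kappa^{2}}{|F|}\sum_{\gamma\in F}(\pi(\gamma)-1)^{*}(\pi(\gamma)-1)
\end{equation}
for any unitary representation $\pi$ of $\Gamma$, where $\Pi$ is the projection onto
the invariant vectors. From now on $\gamma$ ranges over $F$.

Let $\pi_{0}$ be the trivial representation of dimension $n_{0}=1$. For $k\geq 1$ let
$\ell_{k}$ be the $k$-th prime, and let $\pi_{k}$ be the representation of $\Gamma$ on the
functions with sum zero on the projective plane over $\ZZ/\ell_{k}\ZZ$.
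The action on this plane is doubly transitive, so $\pi_{k}$ is irreducible. We regard it as
a representation by unitary matrices of size $n_{k}=\ell_{k}^{2}+\ell_{k}$.
Bertrand's postulate gives $n_{k}<n_{k+1}\leq 6n_{k}$, and by Chebyshev's estimates
the numbers
$$ \nu_{k}=n_{0}+\ldots+n_{k} $$
grow at most polynomially. Write $1_{k}$ for the identity matrix of size $n_{k}$, and
$J_{k}$ for the $n_{k+1}\times n_{k}$ matrix of the inclusion of the first $n_{k}$ coordinates.

\begin{dfn} \rm \label{dfn:block}
A {\em block decomposition} of an admissible algebra $A$ consists of mutually orthogonal
non-zero projections $r_{0},\ldots,r_{N}$ and of partial isometries $t_{k,\alpha}$, for
$0\leq k\leq N$ and $1\leq\alpha\leq n_{k}$, such that
$$ t_{k,\alpha}^{*}t_{k,\alpha}=q_{k}\;,\qquad
   \sum_{k,\alpha}t_{k,\alpha}t_{k,\alpha}^{*}=1\;,\qquad t_{0,1}=q_{0}\;, $$
where $q_{k}=r_{k}+\ldots+r_{N}$.
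\end{dfn}

Fix a block decomposition of $A$. For a scalar $n_{i}\times n_{k}$ matrix $T$ and
$b\in q_{i}Aq_{k}$ we write
$$ T\ten b=\sum_{\alpha,\beta}T_{\alpha\beta}\,t_{i,\alpha}\,b\,t_{k,\beta}^{*}\in A\;. $$
The projections $P_{k}=1_{k}\ten q_{k}$ add up to $1$, and $1_{0}\ten b=b$. Put
$$ u_{\gamma}=\sum_{k=0}^{N}\pi_{k}(\gamma)\ten q_{k}\;,\qquad
   V=\sum_{k=0}^{N-1}J_{k}\ten q_{k+1}\;,\qquad
   l=\sum_{k=0}^{N}1_{k}\ten r_{k}\;. $$
Then $u_{\gamma}$ is a unitary, $V$ is a partial isometry and $l$ is a projection.
There is a unital $*$-homomorphism
$$ \iota:\bigoplus_{i}r_{i}Ar_{i}\longrightarrow A\;,\qquad
   \iota(b)=\sum_{k}1_{k}\ten q_{k}b\;. $$
Its image commutes with $u_{\gamma}$, $V$, $l$ and $P_{k}$, and we have $P_{0}\iota(b)=b$.

Define positive contractions $E_{k}:A\rightarrow q_{k}Aq_{k}$ and seminorms on $A$ by
$$ E_{k}(X)=\frac{1}{n_{k}}\sum_{\alpha}t_{k,\alpha}^{*}Xt_{k,\alpha}\;,\qquad
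   \|X\|_{k}=\|E_{k}(X^{*}X)\|^{1/2}\;. $$
For $b\in q_{k}Aq_{k}$ we have $E_{k}(X(1_{k}\ten b))=E_{k}(X)b$, and likewise on the left.
Any trace satisfies $\tau(X)=\sum_{k}n_{k}\tau(E_{k}(X))$.
We also write $\|X\|_{\tau}=\tau(X^{*}X)^{1/2}$.

\begin{prop} \label{prop:gap}
For any $X,Y\in A$ we have:
\begin{enumerate}
\item [(i)]
      $\|YX\|_{k}\leq\|Y\|\,\|X\|_{k}$, $\|X\|_{k}\leq\|X\|$ and $\|X\|_{0}=\|XP_{0}\|$.
      If $k<N$, then $\|XV\|_{k}\leq\sqrt{6}\,\|X\|_{k+1}$, and
      $\|J_{k}\ten b\|_{k}=\|b\|$ for $b\in q_{k+1}Aq_{k}$.
\item [(ii)]
      $\|X-1_{k}\ten E_{k}(X)\|_{k}\leq\kappa\max_{\gamma}\|[X,u_{\gamma}]\|$.
\item [(iii)]
      If $v$ is a partial isometry with $\|[v,u_{\gamma}]\|\leq\eta$ for all $\gamma$,
      and $P$ is a sum of some of the projections $P_{k}$, then
      $\|[P,v]\|_{\tau}\leq 2\kappa\sqrt{2\eta}\,\|v\|_{\tau}$.
\end{enumerate}
\end{prop}
\begin{proof}
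(i) Since $Vt_{k,\alpha}=t_{k+1,\alpha}$ and $n_{k+1}\leq 6n_{k}$, we have
$E_{k}(V^{*}X^{*}XV)\leq 6E_{k+1}(X^{*}X)$. The rest is immediate from the definitions.

(ii) Let $\HH$ be the direct sum, over $0\leq i\leq N$, of the spaces of scalar
$n_{i}\times n_{k}$ matrices, with the inner product $n_{k}^{-1}\mathrm{Tr}(S^{*}T)$.
The group $\Gamma$ acts unitarily on the $i$-th summand, by multiplication with
$\pi_{i}$ from the left and with $\pi_{k}^{-1}$ from the right.
By Schur's lemma the invariant vectors of $\HH$ are the multiples of $1_{k}$.

The coefficients $t_{i,\alpha}^{*}Xt_{k,\beta}$ form a vector $\xi(X)$ in the Hilbert
$A$-module $\HH\ten A$, and $\langle\xi(X),\xi(X)\rangle=E_{k}(X^{*}X)$.
The element $\gamma$ maps $\xi(X)$ to $\xi(u_{\gamma}Xu_{\gamma}^{*})$, while $\Pi$ maps
it to $\xi(1_{k}\ten E_{k}(X))$. The inequality (\ref{eq:T}) between operators on $\HH$ remains
true on $\HH\ten A$. With $X_{k}=X-1_{k}\ten E_{k}(X)$ and
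$X_{\gamma}=u_{\gamma}Xu_{\gamma}^{*}-X$, it gives
\begin{equation} \label{eq:gap}
E_{k}(X_{k}^{*}X_{k})\leq\frac{\kappa^{2}}{|F|}\sum_{\gamma}E_{k}(X_{\gamma}^{*}X_{\gamma})\;.
\end{equation}
Now take norms.

(iii) The element $v'=\sum_{k}1_{k}\ten E_{k}(v)$ commutes with $P$.
Apply $n_{k}\tau$ to (\ref{eq:gap}) with $X=v$ and sum over $k$. This yields
$\|v-v'\|_{\tau}\leq\kappa\max_{\gamma}\|u_{\gamma}vu_{\gamma}^{*}-v\|_{\tau}$. Since $v$
is a partial isometry, we have $|\tau(v^{*}Y)|\leq\|Y\|\tau(v^{*}v)$ for all $Y$, and hence
$$ \|u_{\gamma}vu_{\gamma}^{*}-v\|_{\tau}^{2}
   =2\,\mathrm{Re}\,\tau(v^{*}(v-u_{\gamma}vu_{\gamma}^{*}))\leq 2\eta\|v\|_{\tau}^{2}\;. $$
The claim follows because $\|[P,v]\|_{\tau}\leq 2\|v-v'\|_{\tau}$.
\end{proof}

Among the projections which almost commute with $u_{\gamma}$ and $V$, we want to
recognize those which behave like
$$ e_{I}=\iota(\sum_{i\in I}r_{i})\;,\qquad I\subset\{0,\ldots,N\}\;. $$
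For projections $e$, $g$ and a partial isometry $v$, let $\psi(e,v,g)$ be the largest of the
numbers
$$ \|[v,u_{\gamma}]\|\;,\qquad \|g(1-v^{*}elv)g\|\;,\qquad \|g(1-(1-e)l)g\|\;. $$
Then put
$$ \psi(e)=\inf\{\,\min(1,\psi(e,v,g))\;|\;g\neq 0\,,\;[v^{*}v]\leq 2[g]\,\}\;. $$
Informally, $\psi(e)$ is small if an almost invariant partial isometry moves a large part of its
support from $(1-e)l$ into $el$. The conditions on $v$ and $g$ are definable by
Proposition \ref{prop:def}, so $\psi$ is a formula in $e$, $u_{\gamma}$ and $l$.
Put $\eta_{0}=(1+(4\kappa+1)^{2})^{-1}$.

\begin{prop} \label{prop:central}
We have $\psi(e_{I})\geq\eta_{0}$ for any $I\subset\{0,\ldots,N\}$.
\end{prop}
\begin{proof}
Let $P=\sum_{k\in I}P_{k}$. Then $e_{I}l\leq P$ and $(1-e_{I})l\leq 1-P$.
Take $v$ and $g\neq 0$ with $[v^{*}v]\leq 2[g]$ and $\eta=\psi(e_{I},v,g)<1$. We get
$gv^{*}Pvg\geq(1-\eta)g$ and $gPg\leq\eta g$. As $\|v\|_{\tau}\leq\sqrt{2}\,\|g\|_{\tau}$,
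Proposition \ref{prop:gap} (iii) gives
$$ \sqrt{1-\eta}\,\|g\|_{\tau}\leq\|Pvg\|_{\tau}\leq\|[P,v]\|_{\tau}+\|Pg\|_{\tau}
   \leq(4\kappa+1)\sqrt{\eta}\,\|g\|_{\tau}\;. $$
Therefore $\eta\geq\eta_{0}$.
\end{proof}

In the rest of this section, $X\approx Y$ means that $\|X-Y\|\leq C\delta$
for an absolute constant $C$. In particular, $C$ does not depend on $A$, $N$ or $k$.

\begin{prop} \label{prop:chain}
Let $\delta>0$ be smaller than a suitable absolute constant, and let $e\in A$ be a
projection with
$$ \|[e,u_{\gamma}]\|\leq\delta\;,\qquad\|[e,V]\|\leq\delta\;,\qquad
   \psi(e)\geq\eta_{0}-\delta\;. $$
Then there are projections $f_{k}\leq q_{k}$ and $g_{k}\in\{0,r_{k}\}$, for $0\leq k\leq N$,
such that
$$ f_{k}\approx E_{k}(e)\;,\qquad f_{k}\approx g_{k}+f_{k+1}\;,\qquad f_{0}\approx eP_{0}\;, $$
where $f_{N+1}=0$.
\end{prop}
\begin{proof}
Put $b_{k}=E_{k}(e)$. By Proposition \ref{prop:gap} (ii) we have
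$\|e-1_{k}\ten b_{k}\|_{k}\leq\kappa\delta$. For $k=0$ this says that $eP_{0}\approx b_{0}$.
Furthermore, the element
$$ b_{k}-b_{k}^{2}=E_{k}((e-1_{k}\ten b_{k})^{2}) $$
has norm at most $\kappa^{2}\delta^{2}$, so $b_{k}\approx f_{k}$ for a projection
$f_{k}\leq q_{k}$. For $k<N$ we have
$$ J_{k}\ten(q_{k+1}b_{k}-b_{k+1})
   =V(1_{k}\ten b_{k}-e)+[V,e]+(e-1_{k+1}\ten b_{k+1})V\;. $$
If we apply $\|\cdot\|_{k}$ and use Proposition \ref{prop:gap} (i), we obtain
$q_{k+1}b_{k}\approx b_{k+1}$. Taking adjoints we also get $b_{k}q_{k+1}\approx b_{k+1}$,
and hence
$$ b_{k}\approx r_{k}b_{k}r_{k}+b_{k+1}\;. $$
This is also true for $k=N$ if we put $b_{N+1}=0$. The two summands lie in orthogonal
corners, so $(r_{k}b_{k}r_{k})^{2}\approx r_{k}b_{k}r_{k}$. Thus
$r_{k}b_{k}r_{k}\approx g_{k}$ for a projection $g_{k}\leq r_{k}$, and
$f_{k}\approx g_{k}+f_{k+1}$.

Assume that $g_{k}$ is neither $0$ nor $r_{k}$, for some $k$.
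By Proposition \ref{prop:basic} (iv) there is a non-zero partial isometry $v_{0}$ with
$p=v_{0}^{*}v_{0}\leq r_{k}-g_{k}$ and $v_{0}v_{0}^{*}\leq g_{k}$. The partial isometry
$v=1_{k}\ten v_{0}$ commutes with all $u_{\gamma}$. Put $f=v^{*}v$, and consider the
positive element
$$ Y=v^{*}(1-e)v+fef\in fAf\;. $$
We have $E_{i}(Y)=0$ for $i\neq k$, while
$E_{k}(Y)=v_{0}^{*}(1-b_{k})v_{0}+pb_{k}p$ lies in $pAp$ and satisfies $E_{k}(Y)\approx 0$.
Since $\tau(f)=n_{k}\tau(p)$, it follows that $\tau(Y)\leq C\delta\,\tau(f)$ for an
absolute constant $C$.

By real rank zero there is a positive $Y'\in fAf$ with finite spectrum such that
$\|Y-Y'\|\leq\delta$. Let $g\leq f$ be its spectral projection in $fAf$ for the interval
$[0,3(C+1)\delta]$. Then $gYg\approx 0$ and
$$ 3(C+1)\delta\,\tau(f-g)\leq\tau(Y')\leq(C+1)\delta\,\tau(f)\;. $$
Hence $\tau(g)\geq\frac{2}{3}\tau(f)$, which implies that $g\neq 0$ and $[f]\leq 2[g]$.
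Finally, from $lv=v$ and $lg=g$ we get
$$ g(1-v^{*}elv)g=gv^{*}(1-e)vg\;,\qquad g(1-(1-e)l)g=geg\;. $$
Both elements lie between $0$ and $gYg$. Thus $\psi(e)$ is at most an absolute constant
times $\delta$, and for small $\delta$ this contradicts $\psi(e)\geq\eta_{0}-\delta$.
\end{proof}

\begin{theo} \label{theo:code}
For any $m\geq 1$ there is a formula $\sigma_{m}(z,a)$ with values in $[0,1]$, where $z$ is
an $m$-tuple of cycles and $a$ is a tuple of $|F|+3+3m$ elements of norm at most $2$,
such that for any admissible algebra $A$ we have:
\begin{enumerate}
\item [(i)]
      The value $\sigma_{m}(z,a)$ depends only on $[z]$ and $a$.
\item [(ii)]
      If $x_{0},\ldots,x_{N}\in K(A)^{m}$ satisfy $\sum_{k}\nu_{k}|x_{k}|<1/4$, then there
      is a tuple $a$ such that $\sigma_{m}(z,a)=1$ if $[z]=\sum_{k\in I}x_{k}$ for some
      $I\subset\{0,\ldots,N\}$, and $\sigma_{m}(z,a)=0$ otherwise.
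\end{enumerate}
\end{theo}
\begin{proof}
We name the variables in $a$ as $u_{\gamma}$, $V$, $l$, $P_{0}$ and $\tilde{c}$,
where $\tilde{c}$ has $3m$ entries. Let $\omega(z,a)$ be the infimum, over all projections
$e$, of the largest of the numbers
$$ \|[e,u_{\gamma}]\|\;,\quad\|[e,V]\|\;,\quad\|[e,\tilde{c}]\|\;,\quad
   \eta_{0}-\psi(e)\;,\quad\|z-eP_{0}\tilde{c}\|\;. $$
For a small absolute constant $\delta>0$, to be fixed below, put
$$ \sigma_{m}(z,a)=\sup_{[z']=[z]}\max(0,1-\omega(z',a)/\delta)\;. $$
This is a formula by Proposition \ref{prop:def}, and it satisfies (i).

To prove (ii), choose numbers $\rho_{k}>|x_{k}|$ with $4\sum_{k}\nu_{k}\rho_{k}<1$.
For $k\geq 1$ choose $h_{k}\in K_{0}(A)$ with $3\rho_{k}<\tau(h_{k})<4\rho_{k}$,
and put $h_{0}=[1]-\sum_{k\geq 1}\nu_{k}h_{k}$. Then $\tau(h_{0})>4\rho_{0}$.
As $\sum_{k}h_{k}\leq[1]$, there are mutually orthogonal projections $r_{k}\in A$ of class
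$h_{k}$. The projections $q_{k}=r_{k}+\ldots+r_{N}$ satisfy
$$ \sum_{k}n_{k}[q_{k}]=\sum_{k}\nu_{k}h_{k}=[1]\;, $$
so by cancellation the $r_{k}$ are part of a block decomposition.
By Proposition \ref{prop:basic} (i) there is an $m$-tuple $c_{k}$ of cycles with entries in
$r_{k}Ar_{k}$ such that $[c_{k}]=x_{k}$. Put $c=\sum_{k}c_{k}$ and $\tilde{c}=\iota(c)$,
and take the remaining entries of $a$ from the block decomposition.

For $z=\sum_{k\in I}c_{k}$ we have $z=e_{I}P_{0}\tilde{c}$. The projection $e_{I}$ commutes
with $u_{\gamma}$, $V$ and $\tilde{c}$, so $\omega(z,a)=0$ by Proposition \ref{prop:central}.
This proves that $\sigma_{m}$ equals $1$ on the required classes.

Conversely, suppose that $\omega(z,a)<\delta$, and let $e$ be a projection which shows this.
Take $f_{k}$ and $g_{k}$ from Proposition \ref{prop:chain}, and let $I$ be the set of all $k$
with $g_{k}=r_{k}$. Since $q_{k}$ commutes with $c$, we have
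$$ [f_{k},c]=[f_{k},q_{k}c]\approx[E_{k}(e),q_{k}c]=E_{k}([e,\tilde{c}])\approx 0\;. $$
Thus the compressions by $f_{k}$ of the projections and unitaries which make up $c$
are almost projections and almost unitaries of $f_{k}Af_{k}$. Functional calculus and polar
decomposition give an $m$-tuple $z_{k}$ of cycles with entries in $f_{k}Af_{k}$ such that
$z_{k}\approx f_{k}c$. Put $z_{N+1}=0$. Then
$$ z\approx eP_{0}c\approx z_{0}\;,\qquad z_{k}\approx g_{k}c+z_{k+1}\;. $$
Here $g_{k}c$ equals $c_{k}$ for $k\in I$ and $0$ for $k\notin I$, and it lies in a corner
orthogonal to that of $z_{k+1}$. We fix $\delta$ so small that
Proposition \ref{prop:chain} applies and each of these errors is less than $1$.
Then $[z]=[z_{0}]$ and $[z_{k}]=[g_{k}c]+[z_{k+1}]$ for every $k$,
and therefore $[z]=\sum_{k\in I}x_{k}$.
\end{proof}

\Rem
We do not claim that $e$ is close to $e_{I}$ in norm. The errors along the chain
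are never added up, because each approximate equality is first replaced by an exact
equality in $K$-theory. This is why $\delta$ is independent of $N$.

\section{Marked $K$-groups}  \label{section:mk}

We now use Theorem \ref{theo:code} to speak about integers and about generators of $K(A)$.
The basic step is the following.

\begin{prop} \label{prop:span}
For any $d,m\geq 1$, the relation
$$ z\in\ZZ x_{1}+\ldots+\ZZ x_{d} $$
between elements $x_{1},\ldots,x_{d},z$ of $D(A)^{m}$ is definable.
\end{prop}
\begin{proof}
Fix a positive integer $M$ with $\sum_{k\geq 0}\nu_{k}2^{1-k}<M/8$.
By a {\em configuration} we mean a tuple $s=(X_{1},\ldots,X_{d},Z)$ whose entries are pairs
$(y,w)\in K(A)^{m}\times K(A)^{m}$. Its {\em value} is the tuple obtained by applying
$(y,w)\mapsto My+w$ to each entry. We call $s$ {\em terminal} if $Z=0$. We write
$s\rightarrow s'$ in the following two cases:
\begin{enumerate}
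\item [(1)] $s$ is obtained from $s'$ by applying $(y,w)\mapsto(2y,w)$ to each entry,
\item [(2)] $s'$ is obtained from $s$ by replacing $Z$ with $Z+X_{i}$ or $Z-X_{i}$, for some $i$.
\end{enumerate}
Put $n=2+2m(d+1)$, and write elements of $K(A)^{n}$ as triples $(\varepsilon,t,s)$ with
$\varepsilon,t\in K(A)$ and $s$ a configuration. We say that a subset $S\subset D(A)^{n}$ is a
{\em certificate} for $(x_{1},\ldots,x_{d},z)$ if there is $\varepsilon>0$ in $D(A)$ such that
\begin{enumerate}
\item [(a)] there is $(\varepsilon,t,s)\in S$ for which $s$ has the value $(x_{1},\ldots,x_{d},z)$, and
\item [(b)] whenever $(\varepsilon,t,s)\in S$, we have $t\geq 0$, and either $s$ is terminal or
            $(\varepsilon,t-\varepsilon,s')\in S$ for some $s'$ with $s\rightarrow s'$.
\end{enumerate}

Suppose first that a certificate exists, finite or not. Start with the triple in (a) and
apply (b) repeatedly. Since $\tau(\varepsilon)>0$, we cannot have $t-j\varepsilon\geq 0$ for all $j$, so
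we arrive at a terminal configuration. The property $Z\in\sum_{i}\ZZ X_{i}$ holds for terminal
configurations, and it passes from $s'$ to $s$ if $s\rightarrow s'$. Hence it holds for the
configuration in (a), and taking values we get $z\in\sum_{i}\ZZ x_{i}$.

Next suppose that $z=\sum_{i}a_{i}x_{i}$, and put $R=\sum_{i}|a_{i}|$. We construct a
certificate to which Theorem \ref{theo:code} applies. Let $L$ be a large integer.
By Proposition \ref{prop:basic} (ii) we can write
$$ x_{i}=M2^{L}y_{i}+w_{i}\;,\qquad |w_{i}|\leq\frac{2^{-L}}{M(R+1)}\;. $$
Put $y=\sum_{i}a_{i}y_{i}$ and $w=\sum_{i}a_{i}w_{i}$. Then $z=M2^{L}y+w$ and
$|w|\leq 2^{-L}/M$. Since $|x_{i}|,|z|\leq 1$, we get $|y_{i}|,|y|\leq 2^{1-L}/M$.
For $0\leq k\leq L$ put
$$ s_{k}=((2^{L-k}y_{1},w_{1}),\ldots,(2^{L-k}y_{d},w_{d}),(2^{L-k}y,w))\;. $$
The value of $s_{0}$ is $(x_{1},\ldots,x_{d},z)$, we have $s_{k}\rightarrow s_{k+1}$ for $k<L$,
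and $|s_{k}|\leq 2^{1-k}/M$. With $R$ further steps of the second kind we continue from
$s_{L}$ to a terminal configuration $s_{N}$, where $N=L+R$, in such a way that
$|s_{k}|\leq(R+1)2^{1-L}$ for $L<k\leq N$. Therefore
$$ \sum_{k=0}^{N}\nu_{k}|s_{k}|<\frac{1}{8}+R(R+1)\,\nu_{L+R}\,2^{1-L}\;, $$
which is less than $1/4$ for large $L$. Now choose $\varepsilon>0$ in $K_{0}(A)$ with
$|\varepsilon|$ so small that the triples $\xi_{k}=(\varepsilon,(N-k)\varepsilon,s_{k})$ still
satisfy $\sum_{k}\nu_{k}|\xi_{k}|<1/4$. Let $S$ be the set of all the sums
$\sum_{k\in I}\xi_{k}$. It lies in $D(A)^{n}$ by Proposition \ref{prop:basic} (i).
The elements of $S$ with first entry $\varepsilon$ are exactly the
$\xi_{k}$, so $S$ is a certificate. By Theorem \ref{theo:code} there is a tuple $a$ for which
$\sigma_{n}(\,\cdot\,,a)$ is the characteristic function of $S$.

It remains to write down the formula. To be a certificate is a first order condition,
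built from the predicate $S$ and from definable relations by Boolean operations and
quantifiers over $D(A)$. Replace in it the predicate $S$ with $\sigma_{n}(\,\cdot\,,a)$,
and translate everything else as in Proposition \ref{prop:def}. We obtain a formula
$\varphi$ with values in $[0,1]$. For an arbitrary tuple $a$, let $S_{a}\subset D(A)^{n}$
be the set on which $\sigma_{n}(\,\cdot\,,a)>1/2$. Induction on first order conditions
shows that a condition is true for $S_{a}$ if its translation is greater than $1/2$, and
false if its translation is less than $1/2$. Moreover, if $\sigma_{n}(\,\cdot\,,a)$
takes only the values $0$ and $1$, then so does every translation. By the two
preceding paragraphs, $\sup_{a}\varphi$ equals $1$ if $z\in\sum_{i}\ZZ x_{i}$, and it is at
most $1/2$ otherwise. Hence $\max(0,2\sup_{a}\varphi-1)$ defines the relation.
\end{proof}

A {\em numeral} is a pair $(y,y')\in D(A)^{2}$ with $y>0$ and $y'\in\ZZ y$. It
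represents the unique integer $n$ with $y'=ny$. The set of numerals is definable,
and every integer is represented by a numeral because $|y|$ can be arbitrarily small.
We call a relation which involves integer variables definable
if it becomes definable when the integers are replaced by numerals. Quantification
over $\ZZ$ then preserves definability.

\begin{prop} \label{prop:arith}
The relation $n_{1}x_{1}+\ldots+n_{d}x_{d}=z$ between integers $n_{i}$ and
elements $x_{i},z\in D(A)$ is definable. So are equality, addition and multiplication
of integers.
\end{prop}
\begin{proof}
Let $(y_{i},y'_{i})$ represent $n_{i}$. The equation holds if and only if
$(z,y'_{1},\ldots,y'_{d})$ lies in the subgroup of $K(A)^{d+1}$ generated by the $d$ elements
$$ (x_{1},y_{1},0,\ldots,0)\;,\;\ldots\;,\;(x_{d},0,\ldots,0,y_{d})\;, $$
so Proposition \ref{prop:span} applies. Next, $n+n'=n''$ if and only if
$ny+n'y+n''(-y)=0$ for some $y>0$ in $D(A)$, and equality is expressed in the same way.
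Finally, $nn'=n''$ if and only if there are $y,z\in D(A)$ with $y>0$, $n'y=z$ and
$nz+n''(-y)=0$.
\end{proof}

For an admissible algebra $A$ we write
$$ \Ell(A)=(K_{0}(A),K_{0}(A)_{+},[1],K_{1}(A))\;. $$

\begin{dfn} \rm \label{dfn:mark}
A {\em marking} of $A$ of length $d$ is a surjective homomorphism
$\mu:\ZZ^{d}\rightarrow K(A)$. Its {\em diagram} is the triple of subsets of $\ZZ^{d}$
$$ \sP_{\mu}=\{v\,|\,\mu(v)^{0}\geq 0\}\;,\quad
   \sU_{\mu}=\{v\,|\,\mu(v)^{0}=[1]\}\;,\quad
   \sN_{\mu}=\{v\,|\,\mu(v)^{1}=0\}\;. $$
\end{dfn}

The diagram determines $\Ell(A)$ up to isomorphism, since
$K_{0}(A)\cong\ZZ^{d}/(\sP_{\mu}\cap-\sP_{\mu})$ and $K_{1}(A)\cong\ZZ^{d}/\sN_{\mu}$.
A subset of $\ZZ^{d}$ is {\em arithmetical} if it is first order definable in
$(\ZZ,+,\cdot)$. A property of triples $(\sP,\sU,\sN)$ of subsets of $\ZZ^{d}$ is
{\em arithmetical} if it is expressed by a first order sentence about the structure
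$(\ZZ,+,\cdot,\sP,\sU,\sN)$.

\begin{theo} \label{theo:mark}
Let $A$ and $B$ be elementarily equivalent admissible algebras. If $A$ has a marking of length
$d$ whose diagram has a given arithmetical property, then so does $B$.
\end{theo}
\begin{proof}
Since $D(A)$ generates $K(A)$, the given marking has the form
$$ \mu(v)=\sum_{i=1}^{d}\sum_{j=1}^{r}v_{i}x_{ij} $$
for some $r$ and some $x_{ij}\in D(A)$. Fix this $r$, and regard the $x_{ij}$ as variables.
The homomorphism $\mu$ is surjective if and only if every $z\in D(A)$ equals $\mu(v)$
for some $v\in\ZZ^{d}$. Let $k$ range over the non-negative integers, let $y$ and $y'$
range over $D(A)$, and let $h$ range over the elements of $D(A)$ with $h^{0}=0$.
By Proposition \ref{prop:basic} we have
\begin{enumerate}
\item [(a)] $v\in\sP_{\mu}$ if and only if $\mu(v)=ky+y'+h$ for some $k$, $h$ and $y,y'\geq 0$,
\item [(b)] $v\in\sU_{\mu}$ if and only if $\mu(v)=[1]+h$ for some $h$, and
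\item [(c)] $v\in\sN_{\mu}$ if and only if $\mu(v)=ky+y'$ for some $k$ and $y,y'\in K_{0}(A)$.
\end{enumerate}
All these conditions are definable by Propositions \ref{prop:def} and \ref{prop:arith}.
Hence the existence of elements $x_{ij}$ for which $\mu$ is a marking whose diagram has the
given property is a definable statement. It is true in $A$, and therefore in $B$.
\end{proof}

The marking of $B$ may depend on the property. In the following two cases this
does no harm.

\begin{theo} \label{theo:rigid}
Let $A$ and $B$ be elementarily equivalent admissible algebras, and let $K(A)$ be finitely
generated. Suppose that
\begin{enumerate}
\item [(i)]  $A$ has a marking whose diagram consists of arithmetical sets, or
\item [(ii)] $A$ has a unique tracial state $\tau$, and $\tau(K_{0}(A))$ has rank two.
\end{enumerate}
Then $\Ell(A)\cong\Ell(B)$.
\end{theo}
\begin{proof}
In case (i), to be equal to the given diagram is an arithmetical property, so
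Theorem \ref{theo:mark} applies directly.

In case (ii) we have $\tau(K_{0}(A))=\frac{1}{n}\ZZ+\theta\ZZ$ for an integer $n\geq 1$
and an irrational number $0<\theta<1/n$. Choose a marking $\mu$ of $A$, of length $d$.
There is a surjective homomorphism $(\lambda,\lambda'):\ZZ^{d}\rightarrow\ZZ^{2}$
such that $\tau(\mu(v)^{0})=\lambda_{\theta}(v)$, where we write
$\lambda_{t}=\frac{1}{n}\lambda+t\lambda'$ for real $t$. Put
$$ \sP_{t}=\{v\,|\,\mu(v)^{0}=0\}\cup\{v\,|\,\lambda_{t}(v)>0\}\;, $$
so that $\sP_{\mu}=\sP_{\theta}$. Let $W\subset(0,1/n)$ be an open interval with rational
endpoints which contains $\theta$, and consider the following property of a triple:
$$ \sU=\sU_{\mu}\;,\quad\sN=\sN_{\mu}\;,\quad
   \sP=\sP_{t}\;\textrm{ for some irrational }t\in W\;. $$
This property is arithmetical. Indeed, cosets of subgroups of $\ZZ^{d}$ are arithmetical sets,
and the quantifier over $t$ is only apparent. If $v_{1}$ and $v_{2}$ are mapped by
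$(\lambda,\lambda')$ to $(n,0)$ and $(0,1)$, then the only possible $t$ is the one
for which the fractions $a/b<t$ with $b>0$ are those with $bv_{2}-av_{1}\in\sP$.

By Theorem \ref{theo:mark}, the algebra $B$ has a marking $\mu'$ with the diagram
$(\sP_{t},\sU_{\mu},\sN_{\mu})$, for some irrational $t\in W$. Fix a tracial state $\tau'$ of $B$,
independently of $W$. The homomorphism $v\mapsto\tau'(\mu'(v)^{0})$ is non-negative
at all integer points of the open half-space $\lambda_{t}>0$, so it is a multiple of
$\lambda_{t}$. Both equal $1$ on $\sU_{\mu}$, so they coincide, and
$$ \tau'(K_{0}(B))=\textstyle\frac{1}{n}\ZZ+t\ZZ\;. $$
The left hand side does not depend on $W$, and this equation has at most two
solutions $t\in(0,1/n)$. Since $W$ can be arbitrarily small, we must have $t=\theta$ for
small $W$. Then $\mu$ and $\mu'$ have the same diagram.
\end{proof}

\section{Noncommutative tori}  \label{section:nt}

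To pass from $K$-theory back to algebras we use the classification theorem in the
following form. Let $\mathcal{C}$ be the class of separable simple nuclear finite $\JS$-stable
$C^{*}$-algebras of real rank zero which satisfy the UCT. They are admissible by the remark
after Definition \ref{dfn:adm}. Two algebras $A,B\in\mathcal{C}$ are isomorphic if and only
if $\Ell(A)\cong\Ell(B)$ (see \cite{CGSTW,GLN,TWW,Win}). Traces need not be
included in the invariant, because in this class they correspond to the states of $K_{0}$.

\begin{cor} \label{cor:rigid}
Let $A\in\mathcal{C}$ have finitely generated $K$-theory and satisfy condition (i) or (ii) of
Theorem \ref{theo:rigid}. If $B$ is a separable simple nuclear $C^{*}$-algebra which satisfies
the UCT and $B\equiv A$, then $B\cong A$.
\end{cor}
\begin{proof}
Finiteness and real rank zero are preserved by elementary equivalence, and so is
$\JS$-stability among separable algebras \cite[Section 2.5]{FHL}. Hence $B\in\mathcal{C}$,
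and $\Ell(A)\cong\Ell(B)$ by Theorem \ref{theo:rigid}.
\end{proof}

Let $d\geq 2$ and let $\Theta$ be a real skew-symmetric $d\times d$ matrix.
The {\em noncommutative torus} $A_{\Theta}$ is the universal $C^{*}$-algebra generated by
unitaries $U_{1},\ldots,U_{d}$ with
$$ U_{k}U_{j}=e^{2\pi i\Theta_{jk}}U_{j}U_{k}\;. $$
It is simple if and only if $\Theta$ is {\em nondegenerate}, which means that
$\Theta v\notin\ZZ^{d}$ for all non-zero $v\in\ZZ^{d}$. In this case it is a $\JS$-stable
inductive limit of circle algebras of real rank zero with a unique tracial state $\tau$
\cite{BKR,EE,Phi,TW}, so it belongs to $\mathcal{C}$.

By a theorem of Elliott \cite{Ell}, the group $K(A_{\Theta})$ is free, with a basis $(v_{I})$
indexed by the subsets $I\subset\{1,\ldots,d\}$. The subsets of even size give a basis of
$K_{0}$ and the others give a basis of $K_{1}$. We have $v_{\emptyset}=[1]$, and for $I$ of
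even size $\tau(v_{I})$ is the Pfaffian $\Pf(\Theta_{I})$ of the submatrix of $\Theta$ with
rows and columns in $I$. This basis defines a marking
$$ \mu_{\Theta} $$
of $A_{\Theta}$ of length $2^{d}$. We describe $\Theta$ by the {\em cuts} of its entries, that is,
by the sets of all $(a,b)\in\ZZ^{2}$ with $b>0$ and $a/b<\Theta_{jk}$.
For nondegenerate $\Theta$, a non-zero class in $K_{0}$ is positive exactly when its trace is.
Hence the diagram of $\mu_{\Theta}$ is first order definable from the cuts over
$(\ZZ,+,\cdot)$, uniformly in $\Theta$. Conversely, the cuts are uniformly definable from
the diagram, because for $j<k$ and $b>0$ we have $a/b<\Theta_{jk}$ if and only if
$bv_{\{j,k\}}-av_{\emptyset}\geq 0$.

A set of nondegenerate matrices is {\em arithmetical} if it is defined by a first order
sentence about $(\ZZ,+,\cdot)$ with the cuts as additional predicates.
It is {\em invariant} if with any $\Theta$ it contains all $\Theta'$ such that
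$A_{\Theta'}\cong A_{\Theta}$.

\begin{theo} \label{theo:tori}
Let $\Theta$ and $\Theta'$ be nondegenerate skew-symmetric $d\times d$ matrices.
\begin{enumerate}
\item [(i)]
      We have $A_{\Theta}\equiv A_{\Theta'}$ if and only if $\Theta$ and $\Theta'$
      belong to the same invariant arithmetical sets.
\item [(ii)]
      If the cuts of $\Theta$ are arithmetical, for instance if its entries are algebraic or
      computable numbers, then any separable simple nuclear $C^{*}$-algebra which satisfies the
      UCT and is elementarily equivalent to $A_{\Theta}$ is isomorphic to $A_{\Theta}$.
\end{enumerate}
\end{theo}
\begin{proof}
Part (ii) follows from Corollary \ref{cor:rigid}, applied with the marking $\mu_{\Theta}$.

For (i), suppose that $A_{\Theta}\equiv A_{\Theta'}$, and let $X$ be an invariant arithmetical set
which contains $\Theta$. Since diagram and cuts are definable from each other, to be the
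diagram of $\mu_{\Theta''}$ for some $\Theta''\in X$ is an arithmetical property.
By Theorem \ref{theo:mark} the algebra $A_{\Theta'}$ has a marking with such a diagram.
Then $\Ell(A_{\Theta'})\cong\Ell(A_{\Theta''})$, so $A_{\Theta'}\cong A_{\Theta''}$ and
$\Theta'\in X$. The same argument applies with $\Theta$ and $\Theta'$ interchanged.

For the converse it is enough to consider sentences $\varphi$ in the original sense whose
$*$-polynomials have coefficients in $\QQ(i)$ and whose connectives are rational
polynomials, as these approximate all sentences in that sense uniformly. We claim that for
rational $r$, the set of nondegenerate $\Theta$ for which $\varphi>r$ in $A_{\Theta}$
is arithmetical. This set is clearly invariant, so the claim completes the proof.

The $\QQ(i)$-linear combinations of the monomials $U_{1}^{k_{1}}\cdots U_{d}^{k_{d}}$
form a dense subset of $A_{\Theta}$, with an enumeration independent of $\Theta$.
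If $x$ is a $*$-polynomial over $\QQ(i)$ in such elements, then $\tau((x^{*}x)^{n})$ is a
trigonometric polynomial in $\Theta$, which can be found by an algorithm. Since $\tau$
is faithful, we have
$$ \|x\|=\lim_{n\rightarrow\infty}\tau((x^{*}x)^{n})^{1/2n}\;. $$
Thus the cut of $\|x\|$ is first order definable from the cuts of $\Theta$, uniformly in $x$ and
$\Theta$. The quantifiers in $\varphi$ may be restricted to the enumerated elements of norm less
than $1$, and the claim follows by induction on formulas.
\end{proof}

\begin{ex} \rm \label{ex:tori}
(1) For $d\geq 3$, part (ii) of Theorem \ref{theo:tori} fails for almost all $\Theta$ if the
hypothesis on the cuts is dropped. The argument is a measure theoretic form of
the one used for AF algebras in \cite{Car}. The group $\SL_{d}(\ZZ)$ acts on the
compact group of skew-symmetric matrices modulo integer ones by
$\Theta\mapsto g^{t}\Theta g$, and this preserves the isomorphism class of $A_{\Theta}$.
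The action is ergodic, because no non-zero element of $\Lambda^{2}\ZZ^{d}$ has a finite orbit.
Each of the countably many invariant arithmetical sets is Borel, and hence null or conull.
Thus there is a conull set of matrices whose tori are all elementarily equivalent.
On the other hand, only countably many $\Theta'$ satisfy $A_{\Theta'}\cong A_{\Theta}$,
since their entries lie in $\tau(K_{0}(A_{\Theta}))$.

(2) For irrational $\theta$, the crossed product of $C(\RR^{2}/\ZZ^{2})$ by the
Furstenberg transformation $(x,y)\mapsto(x+\theta,x+y)$ belongs to $\mathcal{C}$.
It has $K_{0}\cong K_{1}\cong\ZZ^{3}$, and its unique trace maps $K_{0}$ onto $\ZZ+\theta\ZZ$
(see \cite{LP}). Hence Corollary \ref{cor:rigid} applies to it, for every irrational $\theta$.
\end{ex}

In dimension two no hypothesis on the parameter is needed. Write $A_{\theta}$ for the torus
with $d=2$ and $\Theta_{12}=\theta$.

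\begin{theo} \label{theo:rot}
For irrational numbers $\theta$ and $\theta'$, the following are equivalent:
\begin{enumerate}
\item [(i)]   $\theta'\in\pm\theta+\ZZ$.
\item [(ii)]  The algebras $A_{\theta}$ and $A_{\theta'}$ are isomorphic.
\item [(iii)] The algebras $\ell^{\infty}(A_{\theta})/c_{0}(A_{\theta})$ and
              $\ell^{\infty}(A_{\theta'})/c_{0}(A_{\theta'})$ are isomorphic.
\item [(iv)]  Some ultrapower of $A_{\theta}$ is isomorphic to some ultrapower of $A_{\theta'}$.
\item [(v)]   The algebras $A_{\theta}$ and $A_{\theta'}$ are elementarily equivalent.
\end{enumerate}
Moreover, any separable simple nuclear $C^{*}$-algebra which satisfies the UCT and is
elementarily equivalent to $A_{\theta}$ is isomorphic to $A_{\theta}$.
\end{theo}
\begin{proof}
The group $K(A_{\theta})$ is finitely generated, and $\tau(K_{0}(A_{\theta}))=\ZZ+\theta\ZZ$ has
rank two. Corollary \ref{cor:rigid} therefore gives the last assertion, and in particular
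(v) implies (ii). The equivalence of (i) and (ii) is the theorem of \cite{PV,Rie81}.
Clearly (ii) implies (iii), while (iv) implies (v) by the theorem of \L o\'{s}.

To see that (iii) implies (iv), let $A$ be any simple $C^{*}$-algebra. A projection in
$\ell^{\infty}(A)/c_{0}(A)$ lifts to a sequence of projections $p_{n}$. If $p_{n}$ is neither
$0$ nor $1$, then $p_{n}A(1-p_{n})$ contains an element of norm one. Hence the central
projections are exactly the classes of characteristic functions of subsets of $\NN$,
and the maximal ideals of their Boolean algebra correspond to the non-principal ultrafilters
on $\NN$. The quotient of $\ell^{\infty}(A)/c_{0}(A)$ by the closed ideal generated by such a
maximal ideal is the corresponding ultrapower of $A$. An isomorphism as in (iii) preserves
this description, so it induces an isomorphism as in (iv).
\end{proof}

\end{document}
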